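\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,cite}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\Ot}{\widetilde O}
\newcommand{\db}{\bar\partial}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\re}{Re}

\title{The universal finite-size correction of the\\ two-dimensional Coulomb gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Jancovici, Manificat and Pisani conjectured in 1994 that the free energy of a conducting Coulomb gas on a surface of
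size $L$ and Euler characteristic $\chi$ contains the term $(\chi/6)\log L$, whatever the temperature.
For the one-component gas this was known at the determinantal point $\beta=2$.
We prove it for all $0<\beta\leq 2$ on every closed oriented surface, and show that the constant term depends on the
metric only through the determinant of the Laplacian.
The proof rests on a Gaussian decomposition of the Gibbs measure which removes the outlying eigenvalues of its complex Hessian.
\end{abstract}

\section{Introduction and results}

Section~\ref{sec:free} contains the expansion of the free energy and its background.
Section~\ref{sec:pot} extends it to external potentials, and Section~\ref{sec:overview} describes the method.

\subsection{Result for the free energy}\label{sec:free}

Let $\Sigma$ be a closed connected oriented surface of genus $\gamma$, and let $\chi=2-2\gamma$.
For a smooth metric $g$ of area $1$, denote by $dS$, $K$, $d$ and $\Delta\leq0$ its area form, Gaussian curvature, distance and Laplacian.
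The Green function $G$ and its regular part $m$ are defined by
\begin{equation}
-\Delta_yG(x,y)=2\pi(\delta_x-1),\quad \int G(x,y)\,dS(y)=0,\quad m(x)=\lim_{y\to x}\big(G(x,y)+\log d(x,y)\big).
\end{equation}
The Coulomb gas is the probability measure on $X=(x_1,\dots,x_N)\in\Sigma^N$ with energy and partition function
\begin{equation}\label{e:Z}
H_g(X)=\sum_{i<j}G(x_i,x_j)+\frac12\sum_i m(x_i),\qquad
Z_N(g)=\frac{N^{(1-\beta/4)N}}{N!}\int e^{-\beta H_g}\,dS^{N}.
\end{equation}
The prefactor makes $Z_N(g)$ the partition function of $N$ unit charges in a neutralising background of density $1$ on the dilated surface $(\Sigma,Ng)$.
We write $\det'$ for the zeta-regularised determinant without the zero mode, and $\Ot(t)$ for $O(t\log^C\!N)$.

\begin{theorem}\label{thm:main}
Let $0<\beta\leq2$. There are constants $\mathsf f$ and $\mathsf c$, depending only on $\beta$ and $\gamma$, such that for every smooth metric $g$ of area $1$ on $\Sigma$,
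\begin{equation}\label{e:main}
\log Z_N(g)=N\mathsf f-\frac{\chi}{12}\log N+\frac12\log{\det}'(-\Delta_g)+\mathsf c+\Ot(N^{-1/2}).
\end{equation}
\end{theorem}

\paragraph{Interpretation of Theorem~\ref{thm:main}}
For a metric of any area, set $\mathsf D(g)=\log({\det}'(-\Delta_g)/\mathrm{area}(g))$. Polyakov's formula \cite{OPS} states that
\begin{equation}\label{e:polyakov}
\mathsf D(e^{2\sigma}g)-\mathsf D(g)=-\frac1{12\pi}\int\big(|\nabla\sigma|^2+2K\sigma\big)\,dS.
\end{equation}
The second and third terms in \eqref{e:main} therefore add up to $\frac12\mathsf D(Ng)$.
In other words, up to a bulk factor, $Z_N$ is the \emph{inverse} of the partition function of a free field.
This is the prediction of Jancovici, Manificat and Pisani \cite{JMP}, see also \cite{JT,TF}.
Although the charges have short-range correlations, their electric potential is a massless field, and so the gas has the finite-size corrections of a critical system.

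\paragraph{About the condition on $\beta$}
The prediction concerns the whole fluid phase, and also domains with boundary. We only treat $\beta\leq2$ and closed surfaces.
The condition on $\beta$ enters once, in Proposition~\ref{prop:dbar}, where collisions of particles contribute a curvature term proportional to $2-\beta$.

\paragraph{Further related literature}
At $\beta=2$ the gas is determinantal. Exact computations are in \cite{JMP,Fo}, expansions on surfaces in \cite{KMMW,SY,Bo},
and expansions in the plane in \cite{BKS,BYY}, among many others.
For general $\beta$, the term of order $N$ in the plane was identified in \cite{LS}, and the error bounds of \cite{BBNY,AS} are positive powers of $N$.
To our knowledge, neither the logarithmic nor the constant term was known for any $\beta\neq2$.

Boursier and Lebl\'e \cite{BL} recently proved, in the plane and for $\beta\leq 2$, that correlations decay exponentially and that the
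Gibbs state is unique among those with controlled fluctuations. This is the closest earlier work.
We need estimates of a similar kind at finite $N$ and on surfaces of any genus, and prove them directly.

\subsection{Results for external potentials}\label{sec:pot}

In this subsection $0<\beta\leq 2$, and $\E$ is the expectation for the Coulomb gas \eqref{e:Z}.

\begin{theorem}\label{thm:linear}
For every smooth $\psi:\Sigma\to\mathbb R$,
\begin{align}
\log\E\big[e^{\sum_i\psi(x_i)}\big]&=N\int\psi\,dS+\frac1{4\pi\beta}\int|\nabla\psi|^2\,dS+\Ot(N^{-1/2}),\label{e:laplace}\\
\E\Big[\sum_i\psi(x_i)\Big]&=N\int\psi\,dS+\frac1{48\pi^2\beta N}\int K\,\Delta\psi\,dS+\Ot(N^{-3/2}).\label{e:anomaly}
\end{align}
\end{theorem}

The first formula is the analogue on surfaces of the central limit theorem of \cite{LS2,BBNY}.
The correction in the second is the gravitational anomaly predicted in \cite{CLW}.
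The two theorems give an expansion of the type conjectured in \cite{ZW,FK}, for potentials whose equilibrium measure has full support.

\begin{corollary}\label{cor:ZW}
Let $V$ be smooth with $\int V\,dS=0$ and $e^{2\sigma}:=1+\Delta V/(2\pi)>0$. Then
\begin{multline}
\log\E\big[e^{-\beta N\sum_iV(x_i)}\big]=\frac{\beta N^2}{4\pi}\int|\nabla V|^2\,dS-\frac{4-\beta}2N\int\sigma e^{2\sigma}\,dS\\
+\frac{(4-\beta)^2}{16\pi\beta}\int|\nabla\sigma|^2\,dS-\frac1{24\pi}\int\big(|\nabla\sigma|^2+2K\sigma\big)\,dS+\Ot(N^{-1/2}).
\end{multline}
\end{corollary}

\begin{proof}
For metrics of any area, define $G$, $m$, $H_g$ as above, with $\delta_x-1/\mathrm{area}$ in the equation for $G$.
Let $\varsigma$ be the normalised area measure of $g'=e^{2\sigma}g$ and let $\Gamma=\int G(\cdot,y)\,\varsigma(dy)$.
The Green function of $g'$ is $G(x,y)-\Gamma(x)-\Gamma(y)+\int\Gamma\,d\varsigma$, so
\begin{equation}\label{e:conformal}
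H_{g'}=H_g+\frac12\sum_i\sigma(x_i)-N\sum_i\Gamma(x_i)+\frac{N^2}2\int\Gamma\,d\varsigma.
\end{equation}
In the present case $g'$ has area $1$ and $\Gamma=-V$. Hence
\[
\E\big[e^{-\beta N\sum_i V(x_i)}\big]=e^{\frac{\beta N^2}{4\pi}\int|\nabla V|^2dS}\;\frac{Z_N(g')}{Z_N(g)}\;\E_{g'}\big[e^{(\beta/2-2)\sum_i\sigma(x_i)}\big].
\]
Now apply \eqref{e:main}, \eqref{e:polyakov} and \eqref{e:laplace}.
\end{proof}

\subsection{Proof overview}\label{sec:overview}

Our plan comes from the work of Bauerschmidt, Bodineau and Dagallier on Kawasaki dynamics \cite{BBD}.
Their coupling matrix has one outlying eigenvector, and the corresponding collective variable, the magnetisation, is the only obstruction.
Once it is fixed, a Gaussian decomposition of the measure gives estimates that are uniform in the external field.

Here the coupling matrix is the complex Hessian of the energy, see \eqref{e:hessian}.
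It is a positive diagonal matrix minus a matrix of rank $\gamma$, and the part of the magnetisation is played by the Abel--Jacobi sum of the particles.
Fixing this sum exactly would couple distant particles. We instead fix it up to a Gaussian error, whose variance is chosen to cancel the term of rank $\gamma$.
(Gaussian decompositions along outliers are also used in \cite{KLR}.)

The resulting fluctuation measure has a local Hessian. In Appendix~\ref{app} we combine H\"ormander's $\db$ method with the arguments of
Helffer--Sj\"ostrand \cite{HS} and Combes--Thomas \cite{CT} to obtain exponential decay for it, modulo holomorphic functions.
The use of $\db$ estimates for the Ginibre gas is due to Chafa\"i \cite{Ch} and Suzuki, see also \cite{Ro},
and complex-geometric positivity in the range $\beta\leq2$ was exploited by Berman \cite{Be}.
Section~\ref{sec:screen} returns to the original measure and shows that local statistics depend only on the local geometry, and not on $N$.

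Section~\ref{sec:main} deduces the theorems from this locality. The determinant appears because the truncated two-point function regularises
the variation of $G$ in the same way as the heat kernel does. Section~\ref{sec:apriori} contains a priori bounds.

\subsection{Open questions}

1. Does \eqref{e:main} hold for $\beta>2$, in particular for the Laughlin values $\beta=4,6$?

2. Can the method be adapted to droplets with a boundary, where a term of order $\sqrt N$ is expected?

3. We do not compare surfaces of different genus. We expect, but do not prove, that the local limit is always the process of \cite{BL},
so that $\mathsf f$ does not depend on $\gamma$. Is $\mathsf c-\frac12\log\beta$ proportional to $\chi$, as Debye--H\"uckel theory suggests?

\section{Proof of the main theorems}\label{sec:main}

From now on $\beta\in(0,2]$ is fixed and $N$ is large. We set $R=\log^3\!N$, and call a quantity \emph{negligible} if it is $O(e^{-cR})$ for some $c>0$.

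\subsection{Backgrounds and decomposition of the measure}\label{sec:decomp}

For a metric $g$ of area $1$ and a smooth function $W$, consider the probability measure
\begin{equation}\label{e:mu}
\mu(dX)\propto\exp\Big[-\beta\sum_{i<j}G(x_i,x_j)-\sum_iW(x_i)\Big]\,dS^N.
\end{equation}
Let $\alpha=(\alpha_1,\dots,\alpha_\gamma)$ be a basis of holomorphic $1$-forms with $\frac i2\int\alpha_j\wedge\bar\alpha_k=\frac{\pi\beta}2\delta_{jk}$,
and write $\alpha=\alpha(z)\,dz$ in a holomorphic coordinate. Schiffer's formula for the Bergman kernel \cite{SS} reads
\begin{equation}\label{e:schiffer}
\beta\,\partial_z\partial_{\bar w}G(z,w)=-\alpha(z)\cdot\overline{\alpha(w)}\qquad(z\neq w).
\end{equation}
We define the \emph{background} of $\mu$ as the $2$-form $b=b(z)\,d^2z$ given by
\begin{equation}\label{e:b}
2\pi\beta\,b=\big(2\pi\beta(N-1)+\Delta W+2K\big)\,dS+4|\alpha(z)|^2\,d^2z.
\end{equation}
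Its mass is $N+\kappa\chi$, where $\kappa=2/\beta-1/2$. Conversely, a smooth $b$ with this mass determines $W$ up to a constant,
and we call the corresponding measure the \emph{ensemble} $(g,b,N)$.
Adding $\varphi$ to $W$ adds $\Delta\varphi\,dS/(2\pi\beta)$ to $b$.
By \eqref{e:schiffer}, $\Delta m\,dS=(4\pi-K)\,dS-8\beta^{-1}|\alpha|^2d^2z$. The Coulomb gas tilted by $e^{\sum_i\psi(x_i)}$ thus has background
\begin{equation}\label{e:w}
b=(N+w)\,dS,\qquad w=\frac{\kappa K}{2\pi}-\frac{\Delta\psi}{2\pi\beta}.
\end{equation}

If $e^{\ell}$ is the density of $\mu$ in holomorphic coordinates, then away from collisions
\begin{equation}\label{e:hessian}
-\partial_{z_i}\partial_{\bar z_j}\ell=\frac{\pi\beta}2\,b(z_i)\,\delta_{ij}-\alpha(z_i)\cdot\overline{\alpha(z_j)}.
\end{equation}
On a flat torus this is a multiple of $N\delta_{ij}-1$, with the outlying eigenvector $(1,\dots,1)$.
To remove the second term, let $\Lambda\subset\C^\gamma$ be the period lattice of $\alpha$, let $J$ be a fundamental parallelepiped, and set
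\[
A(X)=\sum_i\int_{x_*}^{x_i}\alpha\in\C^\gamma/\Lambda,\qquad Y=\{(X,a)\in\Sigma^N\times\C^\gamma:a\equiv A(X)\}.
\]
Here $x_*$ is a base point, and $Y$ is a covering space of $\Sigma^N$. Let $\hat\mu$ be the lift of $\mu$ to $Y$ multiplied by $e^{-|a|^2}$,
and let $k_u(a)=e^{\bar u\cdot a-|u|^2/2}$. Since $|k_u(a)|^2e^{-|a|^2}=e^{-|a-u|^2}$,
\begin{equation}\label{e:decomp}
\E_\mu[F]=\pi^{-\gamma}\int_J\Big(\int_YF(X)\,|k_u(a)|^2\,d\hat\mu\Big)\,du.
\end{equation}
This writes $\mu$ as a mixture of the \emph{fluctuation measures} proportional to $|k_u|^2\hat\mu$.
Their Hessian is the first term of \eqref{e:hessian} alone.
We also use $\E_\mu$ for the joint law of $(X,a,u)$ in \eqref{e:decomp}.
Under this law $\xi=a-u$ is a standard complex Gaussian vector independent of $X$.

\subsection{Locality}

Fix a constant $M$ and a set of metrics of area $1$ which is relatively compact in the $C^\infty$ topology.
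An ensemble is \emph{admissible} if $g$ is in this set and
\[
b=N(1+\theta)\,dS,\qquad M^{-1}\leq1+\theta\leq M,\qquad\|\theta\|_{L^2}\leq MN^{-1/4}.
\]
A \emph{microscopic chart} is a coordinate $z=\sqrt N\zeta$, where $\zeta^{-1}$ is a holomorphic embedding of a fixed closed disc,
taken from a relatively compact set of embeddings. We write $D_r=\{|z|<r\}$.
Constants may depend on $\beta$, on $M$ and on these two sets, which will be enlarged finitely many times.

Let $\rho^{(k)}$ be the correlation functions, $\rho=\rho^{(1)}$ and $\rho^T=\rho^{(2)}-\rho\otimes\rho$.
They are densities with respect to $d^2z$ when their arguments are coordinates, and with respect to $dS$ when their arguments are points of $\Sigma$.

\begin{lemma}\label{lem:apriori}
The following hold uniformly over admissible ensembles.
\begin{enumerate}
\item[(i)] In microscopic charts $\rho^{(k)}\leq C_k\log^{2k}\!N$, and $\rho^{(k)}$ is H\"older continuous with a fixed exponent and constant $N^{C_k}$.
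\item[(ii)] $N^{-1}\sum_i\delta_{x_i}-dS\to0$ weakly in probability.
\item[(iii)] Every nontrivial Fourier coefficient of the law of $A(X)$ tends to $0$.
\end{enumerate}
\end{lemma}

The lemma is proved in Section~\ref{sec:apriori}. The main input is the next proposition, proved in Section~\ref{sec:screen}.

\begin{proposition}\label{prop:local}
\begin{enumerate}
\item[(i)] For an admissible ensemble and a microscopic chart centred at $x$, $\rho^T(x,y)$ is negligible for $y\notin D_{R/4}$.
\item[(ii)] Let $(g,b,N)$ and $(g',b',N')$ be admissible ensembles on $\Sigma$ with $N\leq N'\leq2N$.
Assume that they have microscopic charts in which $b(z)=b'(z)$ on $D_{2R}$.
Then the laws of the two configurations in $D_{R/2}$ are at negligible total variation distance,
and their correlation functions differ negligibly on $D_{R/4}$.
\end{enumerate}
\end{proposition}

\subsection{Correlations at short distances}

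At each $x\in\Sigma$ there is a holomorphic coordinate $\zeta$ with $\zeta(x)=0$ and
\begin{equation}\label{e:zeta}
g=\big(1-\tfrac12K(x)|\zeta|^2+O(|\zeta|^3)\big)|d\zeta|^2.
\end{equation}
We call a measure \emph{radial} if it is invariant under rotations of $\zeta$.

\begin{lemma}\label{lem:short}
There are numbers $a_N=\Ot(1)$, independent of $g$ and $\psi$, such that the ensemble \eqref{e:w} satisfies
\begin{equation}\label{e:rho}
\rho(x)=N-\frac{\Delta\psi(x)}{2\pi\beta}+a_N\big(K(x)-2\pi\chi\big)+\Ot(N^{-1/2}).
\end{equation}
Moreover, up to an error of total variation $\Ot(N^{-1/2})$, the measure $\rho^T(x,y)\,dS(y)$ equals a radial measure $\lambda_x$ on $\{|\zeta|\leq R/\sqrt N\}$ with
\begin{equation}\label{e:SL}
\int d|\lambda_x|=\Ot(N),\qquad\int|\zeta|^2\,d\lambda_x=-\frac2{\pi\beta}+\Ot(N^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
Fix a metric on $\Sigma$ which contains a flat disc, and let $\mu_0$ be its Coulomb gas.
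It has a microscopic chart in which $b(z)=1$. Denote its intensity at $0$ by $\rho_0$ and its truncated two-point function by $\rho_0^T$.
Let $\tau$ be a smooth radial cutoff which equals $1$ on $D_{2R}$ and vanishes outside $D_{3R}$.
Let $\mu_\varphi$ be obtained from $\mu_0$ by adding $\tau\varphi$ to $W$.
All potentials $\varphi$ below make $\mu_{s\varphi}$ admissible for $s\in[0,1]$. Differentiating in $s$ and using Lemma~\ref{lem:apriori}(i),
\begin{equation}\label{e:taylor}
\partial_s^j\rho^{(k)}_{s\varphi}=\Ot\big(\|\tau\varphi\|_\infty^j\big)\qquad(j,k\leq2).
\end{equation}

In the chart $z=(N+w(x))^{1/2}\zeta$, the background \eqref{e:w} equals $1-K(x)|z|^2/(2N)+\Ot(N^{-3/2})$ on $D_{4R}$.
On $D_{2R}$ it therefore coincides with the background of $\mu_\varphi$, where
\[
\varphi=\varphi_x+\Ot(N^{-3/2}),\qquad\varphi_x(z)=-\frac{\pi\beta K(x)}{16N}|z|^4,
\]
and the error term is a Newtonian potential of the remainder.
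By Proposition~\ref{prop:local}(ii) and \eqref{e:taylor}, the first two correlation functions on $D_{R/4}$ are those of $\mu_{\varphi_x}$ up to $\Ot(N^{-3/2})$.

By \eqref{e:taylor} again, the intensity of $\mu_{\varphi_x}$ at $0$ is $\rho_0+a_N'K(x)/N+\Ot(N^{-2})$, with $a_N'=\Ot(1)$ depending only on $\mu_0$. Hence
\[
\rho(x)=(N+w(x))\rho_0+a_N'K(x)+\Ot(N^{-1/2}).
\]
Integration over $\Sigma$ gives $\rho_0=1+\Ot(N^{-1})$, and subtracting the integrated identity gives \eqref{e:rho}.

Apply Proposition~\ref{prop:local}(ii) to $\mu_{\varphi_x}$ in two charts related by a rotation.
It shows that $\rho^T_{\varphi_x}(0,z)$ is radial on $D_{R/4}$ up to a negligible error.
This function also equals $\rho^T_0(0,z)+\Ot(N^{-1})$.
Together with Proposition~\ref{prop:local}(i), this gives all claims on $\lambda_x$ except for the value of $\int\tau|z|^2\rho_0^T(0,z)\,d^2z$.

To find this value, take $\varphi=\pi\beta|z|^2/(2N)$. The background of $\mu_\varphi$ is $1+1/N$ on $D_{2R}$.
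By Proposition~\ref{prop:local}(ii) in a dilated chart, its intensity at $0$ is $(1+1/N)\rho_0$ up to a negligible error.
By \eqref{e:taylor}, the same intensity is $\rho_0-\int\tau\varphi\,\rho_0^T(0,z)\,d^2z+\Ot(N^{-2})$.
Comparing the two gives the Stillinger--Lovett rule in \eqref{e:SL}.
\end{proof}

\subsection{Variation of the metric}

Let $g_t$ be a smooth family of metrics of area $1$. Dots denote derivatives in $t$, and $h=\dot g$.
The quantities $\dot G$ and $\dot m$ are linear in $h$, and the errors below are uniform for $h$ in bounded subsets of $C^\infty$.
Let $p_\epsilon$ be the kernel of $e^{\epsilon\Delta}$.

\begin{lemma}\label{lem:var}
There is a bounded function $q_h$ on $\Sigma$ such that, for the Coulomb gas,
\begin{align}
\partial_t\log Z_N(g_t)&=\frac{4-\beta}8\int\rho\,\tr h\,dS-\frac\beta2\iint\dot G\,\rho\otimes\rho\,dS^2+\frac1\pi\int q_h\,dS+\Ot(N^{-1/2}),\label{e:varZ}\\
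\iint\dot G\,\partial_\epsilon p_\epsilon\,dS^2&=4\int q_h\,dS+O(\epsilon^{1/2}).\label{e:varheat}
\end{align}
\end{lemma}

\begin{proof}
In isothermal coordinates $\zeta_t$ depending smoothly on $t$, the function $G_t(x,y)+\log|\zeta_t(x)-\zeta_t(y)|$ is smooth.
Thus $\dot G(x,y)$ is a smooth function minus $\re[(\dot\zeta(y)-\dot\zeta(x))/(\zeta(y)-\zeta(x))]$, and is bounded.
As $y\to x$ in a unit direction $e$, the definition of $m$ gives $\dot G(x,y)-\dot m(x)\to-\frac12h(e,e)$.
Set
\[
\Xi_x(y)=\dot G(x,y)-\dot m(x)+\tfrac14\tr h(x).
\]
By Taylor expansion of $\dot\zeta$, the mean of $\Xi_x$ over the circle $|\zeta|=s$ has the form $q_h(x)s^2+O(s^3)$. This defines $q_h$.

Lemma~\ref{lem:short} now gives $\int\Xi_x(y)\rho^T(x,y)\,dS(y)=-\frac2{\pi\beta}q_h(x)+\Ot(N^{-1/2})$.
Since $N$ is fixed, $\int\rho^T(x,y)\,dS(y)=-\rho(x)$. Therefore
\[
2\E[\dot H]=\iint\dot G\,\rho\otimes\rho\,dS^2+\iint\Xi_x(y)\rho^T(x,y)\,dS^2+\frac14\int\rho\,\tr h\,dS.
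\]
As $\partial_t\log Z_N=\frac12\int\rho\tr h\,dS-\beta\E[\dot H]$, this proves \eqref{e:varZ}.

The heat kernel has the expansion $p_\epsilon\sim(4\pi\epsilon)^{-1}e^{-d^2/4\epsilon}(u_0+\epsilon u_1+\cdots)$, which may be differentiated \cite{BGV}.
Here $u_0=1+K(x)d^2/12+O(d^3)$ and $u_1=K(x)/3+O(d)$. Also $d^2=|\zeta|^2(1-K(x)|\zeta|^2/6+O(|\zeta|^3))$ by \eqref{e:zeta}.
It follows that $\partial_\epsilon p_\epsilon(x,y)\,dS(y)$ is radial up to total variation $O(\epsilon^{1/2})$.
It has mass $0$, second moment $4+O(\epsilon^{1/2})$ and absolute third moment $O(\epsilon^{1/2})$.
Integrating $\Xi_x$ against it gives \eqref{e:varheat}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $g_t$ be the pull-back of $g$ by the flow of $v=\nabla\psi$. Then $Z_N(g_t)$ is constant, $\tr h=2\Delta\psi$ and
$\dot G=(v(x)\cdot\nabla_x+v(y)\cdot\nabla_y)G$. Let $\rho$ be the intensity of the untilted gas. We have
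\[
\iint\dot G\,\rho\otimes\rho\,dS^2=4\pi N\int\psi\,(\rho-N)\,dS+O\big(\|\rho-N\|_\infty^2\big).
\]
Since $\int G(x,y)\partial_\epsilon p_\epsilon(x',y)\,dS(y)=-2\pi(p_\epsilon(x',x)-1)$, the left-hand side of \eqref{e:varheat} equals
$2\pi\int p_\epsilon(x,x)\Delta\psi\,dS$, which tends to $\frac16\int K\Delta\psi\,dS$. Thus \eqref{e:varZ} becomes
\begin{equation}\label{e:ward}
2\pi\beta N\int\psi\,(\rho-N)\,dS=\frac1{24\pi}\int K\Delta\psi\,dS+O\big(\|\rho-N\|_\infty+\|\rho-N\|^2_\infty\big)+\Ot(N^{-1/2}).
\end{equation}
Take a metric of nonconstant curvature and $\psi=K$. By \eqref{e:rho} for the untilted gas, the right-hand side is $\Ot(1)$, and we conclude that
\begin{equation}\label{e:aN}
a_N=\Ot(N^{-1/2}).
\end{equation}
Hence $\|\rho-N\|_\infty=\Ot(N^{-1/2})$ for every metric, and \eqref{e:ward} gives \eqref{e:anomaly}.
Finally, $\partial_s\log\E[e^{s\sum_i\psi(x_i)}]$ is the integral of $\psi$ against the intensity of the gas tilted by $s\psi$.
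Inserting \eqref{e:rho} and \eqref{e:aN} and integrating over $s\in[0,1]$ gives \eqref{e:laplace}.
\end{proof}

Define $\cR_N(g)=\log Z_N(g)-\frac12\mathsf D(Ng)$. Theorem~\ref{thm:main} asserts that $\cR_N(g)=N\mathsf f+\mathsf c+\Ot(N^{-1/2})$.

\begin{proposition}\label{prop:metric}
For metrics $g,g'$ of area $1$, one has $\cR_N(g)-\cR_N(g')=\Ot(N^{-1/2})$.
If $g'$ depends on $N$ and $N(g-g')$ is bounded in $C^\infty$, the difference is $\Ot(N^{-3/2})$.
\end{proposition}

\begin{proof}
By Moser's theorem \cite{Mo}, we may pull $g'$ back by a diffeomorphism so that it has the area form $dS$ of $g$.
In the second case Moser's construction gives a diffeomorphism within $O(1/N)$ of the identity in every $C^k$.
Let $g_t$ be the metric conformal to $(1-t)g+tg'$ with area form $dS$.
Then $\tr h=0$ and $\int\dot G(x,y)\,dS(y)=0$, so that $\rho$ may be replaced by $\rho-N$ in \eqref{e:varZ}. By \eqref{e:rho} and \eqref{e:aN},
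\[
\partial_t\log Z_N(g_t)=\frac1\pi\int q_h\,dS+\Ot(N^{-1/2}).
\]
On the other hand, $\log\det'(-\Delta)$ is the limit as $\epsilon\to0$ of $-\int_\epsilon^\infty(\operatorname{Tr}e^{s\Delta}-1)\,ds/s$
plus counterterms which depend only on $\epsilon$, the area and $\chi$. With $L=-\Delta$ acting on functions of mean zero, the $t$-derivative of this expression is
\[
\operatorname{Tr}\big(\dot LL^{-1}e^{-\epsilon L}\big)=\operatorname{Tr}\big(\partial_t(L^{-1})\,\partial_\epsilon e^{-\epsilon L}\big)=\frac1{2\pi}\iint\dot G\,\partial_\epsilon p_\epsilon\,dS^2.
\]
By \eqref{e:varheat}, $\partial_t\log\det'(-\Delta_{g_t})=\frac2\pi\int q_h\,dS$. Therefore $\partial_t\cR_N(g_t)=\Ot(N^{-1/2})$.
This derivative is linear in $h$, and in the second case the bound can be applied to $Nh$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:add}

It remains to compare different values of $N$. Fix a smooth radial probability density $s$ supported in the unit disc, and set
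\begin{equation}\label{e:ur}
s_r(z)=r^{-2}s(z/r),\qquad u_r=\log|\cdot|-s_r*\log|\cdot|.
\end{equation}
By Newton's theorem, $u_r\leq0$ and $u_r$ vanishes outside $D_r$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:metric}, we may assume that $g$ contains a flat disc, say of radius $3\delta$ and centre $p$.
Let $\delta\sqrt N/2\leq r\leq\delta\sqrt N$. We work with the metric $g_+=(N+1)g$, which equals $|dz|^2$ on the flat disc, and with
\[
g_-=e^{2\sigma}g_+,\qquad e^{2\sigma}=1-s_r(z).
\]
The metric $g_-$ has area $N$, and $N(g_-/N-g)$ is bounded in $C^\infty$.

\smallskip\noindent\emph{Step 1: an exact identity.}
For $g_+$, the function $G(x,\cdot)$ has Laplacian $2\pi/(N+1)$ away from $x$. Averaging over circles gives
\[
Gs_r(x):=\int G(x,z)s_r(z)\,d^2z=G(x,p)+u_r(x)+c_r,\qquad c_r=\frac{\pi}{2(N+1)}\int|z|^2s_r\,d^2z.
\]
Averaging once more, $\int s_r\,Gs_r\,d^2z-m(p)-2c_r$ depends only on $r$. So does $(N+1)c_r$.
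Thus \eqref{e:conformal}, in which now $N\Gamma=-Gs_r$, gives
\[
H_{g_-}(X)=H_{g_+}(X,p)+\sum_{i\leq N}\big(\tfrac12\sigma+u_r\big)(x_i)+C(r),
\]
with $C(r)$ depending only on $r$. Let $\rho_+(0)$ be the intensity at $p$, in the coordinate $z$, of the gas with $N+1$ particles.
Let $\E_-$ refer to the gas with $N$ particles and metric $g_-/N$. Integrating $e^{-\beta H_{g_+}(X,p)}$ over $X$ gives
\begin{equation}\label{e:step}
\log\frac{Z_{N+1}(g)}{Z_N(g_-/N)}=\beta C(r)-\log\rho_+(0)+\log\E_-\big[e^{\sum_i\varphi_r(x_i)}\big]=:I_N(r),
\end{equation}
where $\varphi_r=\beta u_r+(\beta/2-2)\sigma$.
By \eqref{e:polyakov}, $\mathsf D(g_+)-\mathsf D(g_-)=\frac1{12\pi}\int|\nabla\sigma|^2d^2z=O(N^{-2})$.
With Proposition~\ref{prop:metric}, we obtain
\begin{equation}\label{e:dN}
d_N:=\cR_{N+1}(g)-\cR_N(g)=I_N(r)+\Ot(N^{-3/2}).
\end{equation}

\smallskip\noindent\emph{Step 2: dependence on $N$.}
We claim that $I_N(r)-I_{N'}(r)$ is negligible for $N\leq N'\leq2N$ and $r=\delta\sqrt N$.
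For the term $\log\rho_+(0)$ this follows from Proposition~\ref{prop:local}(ii), since $\rho_+(0)\to1$.

For the last term of \eqref{e:step}, fix $r_0$ with $s_{r_0}\leq\frac12$, and write $\varphi_r=\beta u_{r_0}+\varphi$.
Then $\varphi$ is smooth, supported in $D_r$, and $O(\log N)$.
Let $\E_t$ and $\rho_t$ refer to the gas $\E_-$ tilted by $e^{t\sum_i\varphi(x_i)}$. We have
\[
\log\E_-\big[e^{\sum_i\varphi_r(x_i)}\big]=\int_0^1\!\!\int\varphi\,\rho_t\,d^2z\,dt+\log\E_1\big[e^{\beta\sum_iu_{r_0}(x_i)}\big].
\]
The tilted ensembles are admissible. On the flat disc their backgrounds are
\[
b_t(z)=(1-t)\Big(1-s_r-\frac\kappa{2\pi}\Delta\sigma\Big)+t(1-s_{r_0}),
\]
which depend on $r$ but not on $N$. By Proposition~\ref{prop:local}(ii), passing from $N$ to $N'$ changes $\rho_t$ negligibly on $D_r$,
and it changes the last expectation negligibly.
This expectation is at least $e^{-C\log^2N}$ by Jensen's inequality and Lemma~\ref{lem:apriori}(i), so its logarithm also changes negligibly.

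\smallskip\noindent\emph{Step 3: conclusion.}
By \eqref{e:dN} and Step 2, $d_N-d_{N'}=\Ot(N^{-3/2})$ for $N\leq N'\leq2N$.
Summing over dyadic scales gives $d_N=\mathsf f+\Ot(N^{-3/2})$ for some $\mathsf f$.
Summing over $N$ gives $\cR_N(g)=N\mathsf f+\mathsf c+\Ot(N^{-1/2})$.
\end{proof}

\section{Screening and locality}\label{sec:screen}

This section proves Proposition~\ref{prop:local}. Fix an admissible ensemble and a microscopic chart, and let $1\leq r<r'\leq3R$.
For an open set $O\subset\Sigma$, a locally bounded measurable function on $Y$ is called \emph{holomorphic in $O$}
if, for each $i$, it is holomorphic in $x_i\in O$ when the other particles are fixed.
Let $\Pi$ be the orthogonal projection of $L^2(\hat\mu)$ onto the symmetric holomorphic functions.
The estimate for the fluctuation measures is as follows, and is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:dbar}
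Let $f,f'\in L^2(\hat\mu)$. Assume that $f$ is symmetric and holomorphic in $\Sigma\setminus\overline{D_r}$, and that $f'$ is holomorphic in $D_{r'}$. Then
\begin{equation}
|\langle f-\Pi f,f'\rangle|\leq Ce^{-c(r'-r)}\|f\|\,\|f'\|.
\end{equation}
\end{proposition}

\subsection{Recovering the original measure}

On the sphere the range of $\Pi$ consists of the constants. In higher genus it is infinite-dimensional, and we must show that a local observable acts on it as a scalar.
We do so by showing that it almost commutes with the Weyl operators.
This is modelled on the physical picture of degenerate quantum Hall states in \cite{WN}.

\begin{proposition}\label{prop:screen}
Let $F$ be a bounded real function of the configuration in $D_r$.
Let $U(X,a,u)$ be holomorphic in $D_{r'}$ for each $u$. Then
\begin{equation}
|\cov_\mu(F,U)|\leq Ce^{-c(r'-r)}\|F\|_\infty\,\E_\mu[|U|^2]^{1/2}.
\end{equation}
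\end{proposition}

\begin{proof}
Assume that $\E_\mu[F]=0$ and $\|F\|_\infty\leq1$, and let $\epsilon=e^{-c(r'-r)}$.

\smallskip\noindent\emph{Step 1: Toeplitz operators.}
Let $\cF$ be the Hilbert space of entire functions on $\C^\gamma$ which are square integrable for $e^{-|a|^2}da/|J|$.
For a bounded function $\Phi$ on $Y$, define the operator $T[\Phi]$ on $\cF$ by
\[
\langle T[\Phi]P,P'\rangle_\cF=\int\Phi\,P(a)\overline{P'(a)}\,d\hat\mu.
\]
For $k\in\C^\gamma$ let $e_k(a)=e^{k\cdot\bar a-\bar k\cdot a}$, and let $\Lambda^*$ be the lattice of those $n$ for which $e_n$ is $\Lambda$-periodic.
The compression to $\cF$ of multiplication by $e_k$ is $e^{-|k|^2/2}\cW_k$, where
$\cW_kP(a)=e^{-\bar k\cdot a-|k|^2/2}P(a+k)$ is unitary.
For bounded $\Phi=\Phi(X)$, Poisson summation gives, first on polynomials and then by density,
\begin{equation}\label{e:poisson}
T[\Phi e_k]=\sum_{n\in\Lambda^*}\E_\mu\big[\Phi\,e_{-n}(A)\big]\,e^{-|k+n|^2/2}\,\cW_{k+n}.
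\end{equation}
In particular $\|T[\Phi e_k]\|\leq C\E_\mu|\Phi|$. By Lemma~\ref{lem:apriori}(iii), in operator norm and uniformly for $k\in J$,
\begin{equation}\label{e:Tek}
T[1]=1+o(1),\qquad T[e_k]=e^{-|k|^2/2}\cW_k+o(1).
\end{equation}

\smallskip\noindent\emph{Step 2: the range of $\Pi$ is $\cF$.}
For $N>2\gamma$, the theorems of Abel and Riemann--Roch show that $A$ makes the symmetric power of $\Sigma$ a holomorphic bundle of projective spaces over $\C^\gamma/\Lambda$.
They also show that each fibre contains a configuration of distinct points.
A symmetric holomorphic function on $Y$ is therefore an entire function of $a$.
Moreover, the law of $A$ is bounded below by a positive ($N$-dependent) multiple of the Haar measure, so such a function is in $\cF$ if it is in $L^2(\hat\mu)$.
The converse holds because $T[1]$ is bounded. Consequently $\Pi(FP)=T[1]^{-1}T[F]P$ for $P\in\cF$.

\smallskip\noindent\emph{Step 3: $T[F]$ is small.}
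Let $B(X)=\sum_{x_i\in D_{r'}}\int_0^{x_i}\alpha$, with integrals taken inside the disc.
Lemma~\ref{lem:apriori}(i) gives $\E_\mu|B|=\Ot(N^{-1/2})$.
The function $\Phi_k=e_k(a-B)$ does not change when a particle moves inside $D_{r'}$.
Proposition~\ref{prop:dbar} with $f=FP$ and $f'=\bar\Phi_kP'$ gives
\[
\big\|T[F\Phi_k]-T[\Phi_k]T[1]^{-1}T[F]\big\|\leq C\epsilon.
\]
Replacing $k$ by $-k$ and taking adjoints gives the same bound with the three factors in reverse order.
By \eqref{e:poisson} and \eqref{e:Tek}, $T[\Phi_k]=e^{-|k|^2/2}\cW_k+o(1)$. Hence, for $k\in J$,
\[
\big\|T[F]-\cW_k^*T[F]\cW_k\big\|\leq C\epsilon+o(1)\|T[F]\|.
\]
We have $\cW_k^*\cW_n\cW_k=e_n(-k)\cW_n$. By \eqref{e:poisson}, the average of $\cW_k^*T[F]\cW_k$ over $k\in J$ is thus $\E_\mu[F]=0$.
It follows that $\|T[F]\|\leq C\epsilon$.

\smallskip\noindent\emph{Step 4: conclusion.}
By Steps 2 and 3, $\|\Pi(Fk_u)\|\leq C\epsilon$. Proposition~\ref{prop:dbar} then gives
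$|\langle Fk_u,Uk_u\rangle|\leq C\epsilon\|Uk_u\|$. Integrate over $u\in J$, and use \eqref{e:decomp} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}

By the H\"older bound in Lemma~\ref{lem:apriori}(i), a correlation function differs negligibly from its average over discs of radius $e^{-c'R}$.
Taking $c'$ small, it suffices to prove estimates for numbers of particles in such discs.
Part (i) then follows from Proposition~\ref{prop:screen} with $r=1$ and $r'=R/5$.
For part (ii), let $F$ be a function of the configuration in $D_{R/2}$ with $|F|\leq1$.

\paragraph{The case $N=N'$}
By the disc theorem, the map which identifies the two charts extends from a neighbourhood of fixed size to an orientation-preserving diffeomorphism of $\Sigma$.
By compactness, these diffeomorphisms can be chosen in a relatively compact set.
We may thus assume that the charts coincide.
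Let $g_t$ be conformal to $(1-t)g+tg'$ with area form $(1-t)dS+t\,dS'$, and let $b_t=(1-t)b+tb'$.
The ensembles $\mu_t=(g_t,b_t,N)$ are admissible, and on $D_{2R}$ neither their complex structure nor their background depends on $t$.

Let $e^{\ell_t}$ be the density of $\mu_t$, so that $\partial_t\E_{\mu_t}[F]=\cov_{\mu_t}(F,\dot\ell_t)$.
The kernel $\dot G_t$ is bounded. Solving \eqref{e:b} with the Green function shows that $\dot W_t=O(N)$. Hence $\dot\ell_t=O(N^2)$.

Choose $\alpha_t$ smoothly in $t$, and let $B_t=\sum_{x_i\in D_{2R}}\int_0^{x_i}\alpha_t$.
Regard $\ell_t-|B_t|^2$ as a function of particles in $D_{2R}$.
Its logarithmic singularities do not depend on $t$, and by \eqref{e:hessian} neither does its complex Hessian.
Thus $\dot\ell_t-2\re(\bar B_t\cdot\dot B_t)$ is pluriharmonic in these particles.
At fixed $u$, the difference $\xi-B_t$ does not change when they move. Therefore
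\[
U=\dot\ell_t-2\re(\bar\xi\cdot\dot B_t)
\]
is also pluriharmonic in them. Since $\xi$ is centred and independent of $X$, $\cov_{\mu_t}(F,\dot\ell_t)=\cov_{\mu_t}(F,U)$.

Fix $u$, the particles outside $D_R$, and the sheet of $Y$. As a function of the remaining $n$ particles, $U$ is pluriharmonic on $D_{2R}^n$.
It is thus the real part of a holomorphic function $U^+$ which is real at the origin.
The Borel--Carath\'eodory inequality on complex lines through the origin gives $|U^+|\leq N^C(1+|\xi|)$ on $D_R^n$.
This defines a function $U^+$ which is holomorphic in $D_R$.
Proposition~\ref{prop:screen} shows that $\partial_t\E_{\mu_t}[F]=\re\cov_{\mu_t}(F,U^+)$ is negligible.

\paragraph{The case $N<N'$}
Let $O$ be a ball of fixed radius at a fixed distance from the centre of the chart, and let $\varsigma$ be a smooth probability measure supported in $O$.
For $N\leq n\leq N'$, let $\mu_n$ be the ensemble with $n$ particles and background $b_n=b+(n-N)\varsigma$.
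Its metric is taken conformal to $g$ with area form $(N\,dS+(n-N)\varsigma)/n$, which makes it admissible.
By the first case, it suffices to show that $\E_{\mu_{n+1}}[F]-\E_{\mu_n}[F]$ is negligible.

For $p\in O$, let $\mu^p$ be the law under $\mu_{n+1}$ of the other $n$ particles given $x_{n+1}=p$.
Define $s_{r_0}$ and $u_{r_0}$ by \eqref{e:ur} in a microscopic chart at $p$, with $r_0$ so large that $s_{r_0}\leq b_{n+1}/2$. By \eqref{e:b},
\[
\mu^p\propto e^{\beta\sum_iu_{r_0}(x_i)}\,\mu^-,
\]
where $\mu^-$ is the admissible ensemble with $n$ particles and background $b_{n+1}-s_{r_0}$.
The exponential factor is at most $1$ and does not depend on the particles in $D_R$.
Its mean under $\mu^-$ is at least $e^{-C\log^2N}$, by Jensen's inequality and Lemma~\ref{lem:apriori}(i).
By Proposition~\ref{prop:screen} and the first case, $\E_{\mu^p}[F]$, $\E_{\mu^-}[F]$ and $\E_{\mu_n}[F]$ differ negligibly.

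Let $n_O$ be the number of particles in $O$. Then
\[
\E_{\mu_{n+1}}[Fn_O]=\int_O\E_{\mu^p}[F]\,\rho(p)\,dS(p).
\]
Up to negligible errors, the right-hand side is $\E_{\mu_n}[F]\,\E_{\mu_{n+1}}[n_O]$, and by Proposition~\ref{prop:screen}
the left-hand side is $\E_{\mu_{n+1}}[F]\,\E_{\mu_{n+1}}[n_O]$.
Since $\E_{\mu_{n+1}}[n_O]\geq1$ by Lemma~\ref{lem:apriori}(ii), the proof is complete. \qed

\section{A priori estimates}\label{sec:apriori}

We prove Lemma~\ref{lem:apriori}. Part (i) is a crude form of the isotropic averaging argument of Thoma \cite{Th}.
Normalise $W$ to have mean zero. By \eqref{e:b} and elliptic regularity,
\begin{equation}\label{e:W}
\|W\|_\infty+\|W\|_{W^{2,2}}\leq CN^{3/4},\qquad\|\nabla W\|_\infty\leq CN.
\end{equation}

\begin{proof}[Proof of (i)]
Let $\pi_1(z)$ be the conditional density of $x_1$ given the other particles, in a microscopic chart.
By \eqref{e:hessian}, $\Delta\log\pi_1\geq2\pi\beta\sum_{j\geq2}\delta_{z_j}-C$.
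Let $L=\log N$, and suppose that $n$ of the other particles lie in $D_L$.
For $z\in D_L$, the mean of $\log\pi_1$ over the disc of radius $10L$ around $z$ is at least $\log\pi_1(z)+\beta n-CL^2$.
By Jensen's inequality and $\int\pi_1\leq1$, we get $\int_{D_L}\pi_1\leq e^{CL^2-\beta n}$.
A union bound shows that $D_L$ contains more than $n$ particles with probability at most $Ne^{CL^2-\beta n}$.
The $k$-th moment of the number of particles in $D_L$ is thus $O(L^{2k})$.

The same mean value inequality bounds $\pi_1(z)$ by $C$ times its integral over the unit disc around $z$.
Applying this to each of $k$ particles gives $\rho^{(k)}\leq C_kL^{2k}$.

That inequality also gives $\pi_1(z)\leq C\min(1,\min_j|z-z_j|^\beta)$.
Let $|z-z'|=\eta$ be small. If some $z_j$ is within $\eta^{1/2}$ of $z$, then $\pi_1(z)$ and $\pi_1(z')$ are both $O(\eta^{\beta/2})$.
Otherwise $|\log\pi_1(z)-\log\pi_1(z')|\leq CN\eta^{1/2}$ by \eqref{e:W}.
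So $\pi_1$ is H\"older continuous with constant $CN$, and integration over the other particles gives the claim for $\rho^{(k)}$.
\end{proof}

For the other two parts, we may pass to a subsequence along which the metrics converge.

\begin{proof}[Proof of (ii)]
By Jensen's inequality, the normalising constant in \eqref{e:mu} is at least $1$.
The relative entropy of $\mu$ with respect to $dS^N$ is nonnegative, so $\beta\E_\mu[\sum_{i<j}G(x_i,x_j)]\leq N\|W\|_\infty=o(N^2)$.
By truncation of $G$, any limit in law $\varsigma$ of the empirical measure satisfies $\E\iint G\,d\varsigma\,d\varsigma\leq0$.
This energy is strictly positive for every probability measure other than $dS$.
\end{proof}

\begin{proof}[Proof of (iii)]
A nontrivial character of $A$ has the form $e^{i\Upsilon}$, where $\Upsilon=\sum_j\int^{x_j}\eta$ and $\eta\neq0$ is a real harmonic form with periods in $2\pi\mathbb Z$.
The vector field $v$ dual to $\eta$ is divergence free. Let $\partial_v$ be the derivative along the flow which moves all particles by $v$.
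This flow preserves $dS^N$ and the collision set.
The kernels $\partial_vG$ and $\partial_v^2G$ are bounded, continuous off the diagonal, and have integral $0$.

Let $\ell$ be the logarithm of the density of $\mu$ with respect to $dS^N$. Integration by parts gives
\[
\E_\mu[(\partial_v\ell)^2]=-\E_\mu[\partial_v^2\ell]=\beta\E_\mu\Big[\sum_{i<j}\partial_v^2G(x_i,x_j)\Big]+\int\rho\,\partial_v^2W\,dS=o(N^2),
\]
by (ii) for the first term, and by (i) and \eqref{e:W} for the second. Integrating by parts again,
\[
\Big|\E_\mu\Big[e^{i\Upsilon}\sum_j|\eta|^2(x_j)\Big]\Big|=\big|\E_\mu[e^{i\Upsilon}\partial_v\ell]\big|=o(N).
\]
By (ii), $N^{-1}\sum_j|\eta|^2(x_j)$ converges to a positive constant. Hence $\E_\mu[e^{i\Upsilon}]\to0$.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop:dbar}}\label{app}

We use two standard facts about a Hermitian holomorphic line bundle over a complete K\"ahler manifold \cite[Sections 1.4 and 3.3]{MM}.
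First, smooth compactly supported $(0,1)$-forms are dense in the domain of $Q(\omega)=\|\db\omega\|^2+\|\db^*\omega\|^2$.
Second, they satisfy the Bochner--Kodaira identity
\begin{equation}\label{e:BK}
Q(\omega)=\|\nabla^{0,1}\omega\|^2+\langle\Theta\omega,\omega\rangle.
\end{equation}
Here $\Theta$ is the sum of the bundle curvature and the Ricci curvature.
Equivalently, it is the complex Hessian of minus the logarithm of the $L^2$ weight, written in holomorphic coordinates and a holomorphic frame.
We may assume that $r'-r\geq6$.

\paragraph{Smoothing the weight}
Fix a point $p$ outside $D_{4R}$. By \cite{GN}, there is a holomorphic immersion $y:\Sigma\setminus\{p\}\to\C$.
Let $\Sigma_\epsilon$ be the complement of a closed coordinate disc of radius $\epsilon$ around $p$, and let $Y_\epsilon\subset Y$ lie above $\Sigma_\epsilon^N$.
Choose a smooth subharmonic $\phi\geq0$ on $\Sigma_\epsilon$, vanishing outside the disc of radius $2\epsilon$, such that the metric
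$(\frac{\pi\beta}2b(z)+\partial_z\partial_{\bar z}\phi)|dz|^2$ is complete.
A convex function of the logarithm of the radius which blows up like the inverse distance to the boundary will do.
Equip $Y_\epsilon$ with the product metric, which is complete and K\"ahler.

Choose $\epsilon'<\min(\epsilon,N^{-2})$ such that $y$ is injective on balls of radius $2\epsilon'$ centred in $\Sigma_\epsilon$.
Then choose $\delta$ such that $|y(x)-y(x')|>\delta$ for $x,x'\in\Sigma_\epsilon$ with $\epsilon'/2\leq d(x,x')\leq\epsilon'$.
Multiply $\hat\mu$ by
\[
\prod_ie^{-\phi(x_i)}\prod_{i<j:\ d(x_i,x_j)<\epsilon'}e^{(2-\beta)u_\delta(y(x_i)-y(x_j))},
\]
with $u_\delta$ from \eqref{e:ur}, and call the result $\hat\mu_\epsilon$.
As $\beta\leq2$, we have $\hat\mu_\epsilon\leq\hat\mu$.
Let $Y^\circ\subset Y$ be the set where the particles are distinct and differ from $p$.
On any compact subset of $Y^\circ$, the two measures coincide for small $\epsilon$.

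At a collision, the density of $\hat\mu_\epsilon$ is $\prod|z_i-z_j|^2$, taken over the colliding pairs, times a smooth positive function.
It therefore defines a smooth metric on the line bundle of functions with at most simple poles on the diagonals.
By \eqref{e:hessian} and the Gaussian factor in $\hat\mu$, the operator in \eqref{e:BK} is
\begin{equation}\label{e:Theta}
\Theta=1+\sum_{i<j}\Theta_{ij}.
\end{equation}
Here $\Theta_{ij}$ is the complex Hessian of $(2-\beta)(s_\delta*\log|\cdot|)(y(x_i)-y(x_j))$ where $d(x_i,x_j)<\epsilon'$, and is zero elsewhere.
It is nonnegative and involves only the components $\omega_i$ and $\omega_j$.

In particular $Q(\omega)\geq\|\omega\|^2$, so that $\db^*$ has closed range.
Let $\Pi_\epsilon$ be the projection of $L^2(\hat\mu_\epsilon)$ onto the holomorphic sections.
Then $f-\Pi_\epsilon f=\db^*\omega$ for some $\omega$ with $\db\omega=0$, and
\begin{equation}\label{e:weak}
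Q(\omega,\omega')=\langle f,\db^*\omega'\rangle\qquad\text{for all $\omega'$ in the domain of $Q$.}
\end{equation}

\paragraph{Multipliers which commute with the curvature}
We would like to weight $\omega_i$ by a function of $|z_i|$, but colliding particles must receive equal weights.
Let $r_i=|z_i|$ if $x_i\in D_{r'}$, and $r_i=r'$ otherwise. Define $\Psi\in\mathbb R^N$ as the minimiser of
\[
\frac12\sum_i(\Psi_i-r_i)^2+\frac1N\sum_{i<j}|\Psi_i-\Psi_j|.
\]
As a proximal map, $(r_i)\mapsto\Psi$ is $1$-Lipschitz for the Euclidean norm.
The condition for a minimum is $r_i-\Psi_i=N^{-1}\sum_{k\neq i}t_{ik}$,
where $|t_{ik}|\leq1$ and $t_{ik}$ is the sign of $\Psi_i-\Psi_k$ whenever this is nonzero.
Thus $|\Psi_i-r_i|\leq1$.
If $\Psi_i>\Psi_j$, then $t_{ik}\geq t_{jk}$ for all other $k$, and so $r_i-r_j>2/N$.
It follows that $\Psi_i=\Psi_j$ on the support of $\Theta_{ij}$.

For a Lipschitz function $\tau:[-1,r'+1]\to\mathbb R$, let $\tau\omega$ be the form with components $\tau(\Psi_i)\omega_i$.
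This operation commutes with each $\Theta_{ij}$. Since the metric is a product, $\nabla^{0,1}$ acts on each component separately.
Hence \eqref{e:BK} and \eqref{e:Theta} give
\begin{align}
Q(\tau\omega)&\leq C\big(\|\tau\|_\infty^2+\|\tau'\|_\infty^2\big)Q(\omega),\label{e:mult}\\
\big|Q(\tau\omega)-\re Q(\omega,\tau^2\omega)\big|&\leq C\sum_i\|\tau'(\Psi_i)\omega_i\|^2,\label{e:IMS}
\end{align}
with $C$ independent of $N$ and $\epsilon$. The multipliers used below are smooth.

\paragraph{Exponential decay}
Let $E(s)=e^{cs}$ with $c>0$ small. By \eqref{e:IMS} and \eqref{e:weak},
\[
\tfrac12Q(E\omega)\leq\big|\langle f,\db^*(E^2\omega)\rangle\big|.
\]
Let $\tau_1$ be a cutoff equal to $1$ for $s\leq r+2$ and to $0$ for $s\geq r+3$.
The $i$-th component of $(1-\tau_1)E^2\omega$ is supported where $r_i\geq r+1$, and there $f$ is holomorphic in $x_i$.
We may thus replace $E^2\omega$ by $(\tau_1E)E\omega$ on the right-hand side. Then \eqref{e:mult} gives
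\[
Q(E\omega)^{1/2}\leq Ce^{cr}\|f\|.
\]
Similarly, let $\tau_2$ equal $0$ for $s\leq r'-3$ and $1$ for $s\geq r'-2$. As $f'$ is holomorphic in $D_{r'}$,
\begin{equation}\label{e:decay}
\big|\langle f-\Pi_\epsilon f,f'\rangle_{\hat\mu_\epsilon}\big|=\big|\langle\db^*(\tau_2\omega),f'\rangle_{\hat\mu_\epsilon}\big|
\leq Ce^{-cr'}Q(E\omega)^{1/2}\|f'\|\leq Ce^{-c(r'-r)}\|f\|\,\|f'\|.
\end{equation}

\paragraph{Removing the smoothing}
The functions $\Pi_\epsilon f$ are symmetric and have norm at most $\|f\|$ in $L^2(\hat\mu_\epsilon)$.
Along a subsequence $\epsilon\to0$, they converge locally uniformly on $Y^\circ$ to a symmetric holomorphic function $P\in L^2(\hat\mu)$.
After multiplication by the square roots of the densities, the convergence also holds weakly in $L^2$.
Thus $\langle\Pi_\epsilon f,f''\rangle_{\hat\mu_\epsilon}\to\langle P,f''\rangle$ for every $f''\in L^2(\hat\mu)$.

Being square integrable, $P$ extends across generic points of $\{x_i=p\}$.
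At a generic collision the weight is $|z_i-z_j|^\beta$ with $\beta\leq2$, which allows at most a simple pole, and symmetry excludes such a pole.
The remaining set has complex codimension two, so $P$ is holomorphic on $Y$.
Finally, $f-\Pi_\epsilon f$ is orthogonal in $L^2(\hat\mu_\epsilon)$ to the range of $\Pi$, and therefore $P=\Pi f$.
Passing to the limit in \eqref{e:decay} proves the proposition. \qed

\end{document}
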